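\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Ob}{\mathcal{O}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[The resonance-free region of a convex obstacle]{On the exact width of the resonance-free region of a generic strictly convex obstacle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The resonances of the Dirichlet Laplacian outside a smooth strictly convex obstacle in $\R^n$, $n\ge2$, lie below a cubic curve determined by the smallest principal curvature. For boundaries of Gevrey order $s<3$ a better curve is known, determined by averages of the curvature along geodesics. We prove that the first curve is the exact one for a generic obstacle of class $C^\infty$, and of each Gevrey order $s>3$. Thus the constant of Harg\'e--Lebeau and Sj\"ostrand--Zworski is generically optimal, and $3$ is the critical Gevrey order. The proof uses a reduction to a confined Stark operator near a point of least curvature.
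\end{abstract}
\maketitle

\section{Introduction}

\subsection{Physical motivation}
A wave that grazes a convex body creeps along its surface and radiates as it goes. At frequency $k$, the local rate of loss is proportional to $k^{1/3}\kappa^{2/3}$, where $\kappa$ is the curvature in the direction of travel \cite{Ke}. These creeping waves are responsible for the longest-lived high-frequency resonances of the body. We work in the following setting.

\begin{assumption}\label{ass}
The obstacle $\Ob\subset\R^n$, $n\ge2$, is a compact convex body with $C^\infty$ boundary $\Gamma$. Its second fundamental form $Q=\dd\nu$ is positive definite, where $\nu$ is the unit normal pointing into $\Omega=\R^n\setminus\Ob$. We write $\kappa_0$ for the minimum of the principal curvatures over $\Gamma$, and $A_0$ for a point where it is attained.
\end{assumption}

The Dirichlet resolvent $R(\lambda)=(-\Delta-\lambda^2)^{-1}:L^2_{\rm comp}(\overline\Omega)\to H^2_{\rm loc}(\overline\Omega)$ continues meromorphically from $\Im\lambda>0$ to the half-plane $\Re\lambda>0$. Its poles are the resonances, and they satisfy $\Im\lambda<0$. The width of the resonance-free region is measured by
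\[
\sigma(\Ob)=\liminf_{\substack{\lambda\ \text{resonance}\\ \Re\lambda\to+\infty}}\ \frac{|\Im\lambda|}{(\Re\lambda)^{1/3}}\,.
\]

Cubic resonance-free regions go back to Babich and Grigoreva \cite{BG} and, for analytic obstacles, to Bardos, Lebeau and Rauch \cite{BLR}. Let $0>-z_1>-z_2>\cdots$ be the zeros of the Airy function $\mathrm{Ai}$. Under Assumption~\ref{ass}, Harg\'e and Lebeau \cite{HL} and Sj\"ostrand and Zworski \cite{SZ95,SZ99} proved that
\begin{equation}\label{eq.HL}
\sigma(\Ob)\ \ge\ \sigma_{\min}(\Ob):=2^{-\frac13}\cos(\tfrac\pi6)\,z_1\,\kappa_0^{\frac23}\,.
\end{equation}
A creeping wave does not stay at $A_0$, so one expects an average of the loss rate to appear instead of its minimum. For analytic boundaries this is a theorem of Sj\"ostrand \cite{Sj96}, implicit in \cite{BLR}:
\begin{equation}\label{eq.av}
\sigma(\Ob)\ \ge\ \sigma_{\rm av}(\Ob):=2^{-\frac13}\cos(\tfrac\pi6)\,z_1\,\sup_{L>0}\,\inf_{\gamma}\frac1L\int_0^LQ(\gamma',\gamma')^{\frac23}\,\dd t\,,
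\end{equation}
where $\gamma$ runs over the unit speed geodesics of $\Gamma$. B.~Lascar and R.~Lascar \cite{LL} extended \eqref{eq.av} to boundaries of Gevrey order $s<3$. One has $\sigma_{\rm av}>\sigma_{\min}$ for every planar obstacle other than a disc, and in any dimension when $\kappa_0$ is attained at finitely many points.

These results leave open which constant is the right one for smooth obstacles, and whether the restriction $s<3$ is needed. As far as we know, no obstacle violating \eqref{eq.av} has been found. We show that for $s>3$ equality holds in \eqref{eq.HL} for a generic obstacle.

The following picture, which plays no part in the proof, explains why. Two ripples of wavelength $\pi/k$, placed on either side of $A_0$, act as weak mirrors and keep part of a creeping wave where the loss is smallest. Gevrey regularity of order $s$ allows ripples of height $e^{-k^{1/s}}$. For $s>3$ the cost of such a reflection is negligible compared with the radiation loss $e^{-ck^{1/3}}$.

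\subsection{Main result}
We identify an obstacle with its support function $p$ on $\Sp=\Sp^{n-1}$. Let $p=\sum_{l\ge0}p_l$ be its expansion in spherical harmonics. For $1<s<\infty$, let $\mathcal G^s$ be the Fr\'echet space of real functions for which all the norms
\[
\Big(\sum_{l\ge0}e^{2j\,l^{1/s}}\|p_l\|_{L^2}^2\Big)^{\frac12},\qquad j=1,2,\dots,
\]
are finite. This is the Gevrey class of order $s$ of Beurling type, and it is contained in the usual Gevrey class of order $s$. Put $\mathcal G^\infty=C^\infty(\Sp;\R)$. The obstacles that satisfy Assumption~\ref{ass} and have $p\in\mathcal G^s$ form an open subset $\mathcal K^s$ of $\mathcal G^s$, hence a Baire space.

\begin{theorem}\label{thm.main}
Let $n\ge2$ and $3<s\le\infty$. For all $\Ob$ in a dense $G_\delta$ subset of $\mathcal K^s$,
\[
\sigma(\Ob)=2^{-\frac13}\cos(\tfrac\pi6)\,z_1\,\kappa_0^{\frac23}\,.
\]
\end{theorem}

\begin{remark}
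\begin{enumerate}[\rm i.]
\item The condition $\sigma_{\rm av}>\sigma_{\min}$ is open, and \eqref{eq.av} fails for a generic $\Ob\in\mathcal K^s$ satisfying it. So the theorem of \cite{LL} extends to no $s>3$, in any dimension.
\item The underlying statement is quantitative. For an analytic obstacle and every large $k$, a deformation of size $e^{-ck^{1/3}}$ produces a resonance near the curve given by \eqref{eq.HL}, with real part $k+O(k^{1/3})$. See Proposition~\ref{prop.main}.
\item We do not decide the case $s=3$, and we do not count the resonances that we produce.
\end{enumerate}
\end{remark}

\begin{remark}
Our starting point is the analysis of the confined Stark effect by Cornean, Krej\v{c}i\v{r}\'{\i}k, Pedersen, Raymond and Stockmeyer \cite{CKPRS}. They localize near one boundary point up to exponentially small errors, pass to tubular coordinates, and find states that are an Airy function in the normal variable times a Gaussian in the tangential one. We use the same reduction, with the curvature in the role of the electric field. The rotation of the normal variable by $\pi/3$, which makes the Stark operator appear, is due to \cite{HL}; see also \cite{SZ95}.

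The principle that a large resolvent lets tiny perturbations create spectrum, and the use of a symmetric kernel to handle multiplicative perturbations, appear in the work of Hager \cite{Ha} and Sj\"ostrand \cite{Sj14}. Holomorphic families of scattering determinants were used for genericity results by Christiansen and Hislop \cite{CH}. Here only real deformations of the boundary are allowed, and we control them through the second variation of the scattering determinant.
\end{remark}

Section~\ref{sec2} computes the Dirichlet-to-Neumann map on a wave packet at $A_0$. Section~\ref{sec3} describes how the scattering determinant responds to a deformation. In Section~\ref{sec4} we derive two bounds on one kernel, which are incompatible unless some deformation has a resonance.

Below, $k$ is a large parameter. The positive constants $c,C,C_j$ may depend on the obstacle and on the other fixed data, but not on $k$ or on the deformation. We often use the two-constants theorem: a bounded holomorphic function on a domain satisfies $|f|\le(\sup_I|f|)^\theta(\sup|f|)^{1-\theta}$, where $I$ is a boundary arc or a closed disc in the domain, and $\theta$ is the harmonic measure of $I$ at the point considered.

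\section{Localization near the curvature minimum}\label{sec2}

Fix $r$ with $\Ob\subset\{|x|<r-1\}$ and put $\Omega_r=\Omega\cap\{|x|<r\}$. We use the classical non-trapping estimate (see \cite{Va} and \cite[Section 4.6]{DZ}). It gives $c_0>0$ such that, for large $k$, the set
\[
Z_k=\{\lambda:\ |\lambda-k|<k^{1/2},\ \Im\lambda>-c_0\}
\]
contains no resonance and, for each fixed $r$,
\begin{equation}\label{eq.nt}
\|R(\lambda)\|_{L^2(\Omega_r)\to H^2(\Omega_r)}\le Ck\,,\qquad\lambda\in Z_k\,.
\end{equation}
The outgoing solution of $(\Delta+\lambda^2)u=0$ with $u|_\Gamma=f$ is $Pf=\tilde f+R(\lambda)(\Delta+\lambda^2)\tilde f$, where $\tilde f$ is a compactly supported extension of $f$. The Dirichlet-to-Neumann map is $N(\lambda)f=\partial_\nu Pf$. By \eqref{eq.nt} and elliptic regularity, for $\lambda\in Z_k$ and $j\ge2$,
\begin{equation}\label{eq.PN}
\|Pf\|_{H^j(\Omega_r)}\le k^{C_j}\|f\|_{H^j(\Gamma)}\,,\qquad\|N\|_{H^2(\Gamma)\to L^2(\Gamma)}\le k^C\,.
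\end{equation}
Green's formula for $\Im\lambda>0$ and analytic continuation give $\int_\Gamma f_1Nf_2=\int_\Gamma f_2Nf_1$.

\subsection{Tubular coordinates}
Write $x=y+t\nu(y)$ with $y\in\Gamma$ and $t>0$, and let $J=\det(1+tQ)$. Then
\[
\Delta=J^{-1}\partial_tJ\partial_t+\Delta_t\,,\qquad\Delta_t=J^{-1}\operatorname{div}_\Gamma J(1+tQ)^{-2}\nabla_\Gamma\,.
\]
The coefficients are holomorphic in $\Re t>0$, so $\Delta$ also acts on functions on $\Sigma=\Gamma\times e^{i\pi/3}[0,1]$. Approximate solutions on $\Sigma$ can be used to compute $N$.

\begin{proposition}\label{prop.green}
Let $\lambda\in Z_k$ with $\Im\lambda>0$, and let $f\in C^\infty(\Gamma)$. Let $v$ be a function on $\Sigma$, smooth in $y$ with values in $H^2$ in the variable $t$, that vanishes near $|t|=1$. Then
\[
\Big|\int_\Gamma\big(f\,\partial_tv-v\,Nf\big)\big|_{t=0}\Big|\le k^C\|f\|_{H^{n+3}(\Gamma)}\,\|(\Delta+\lambda^2)v\|_{L^2(\Sigma)}\,.
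\]
\end{proposition}

\begin{proof}
Extend $u=Pf$ to $\R^n$ by a bounded extension operator in $H^{n+3}$. The function $f_0=-(\Delta+\lambda^2)u$ is supported in $\Ob$, and $\|f_0\|_\infty\le k^C\|f\|_{H^{n+3}}$ by \eqref{eq.PN}. We have
\[
u(y+t\nu)=\int_\Ob G(\rho)f_0(x')\,\dd x'\,,\qquad G(\rho)=\frac i4\Big(\frac{\lambda}{2\pi\rho}\Big)^{\frac n2-1}H^{(1)}_{\frac n2-1}(\lambda\rho)\,,
\]
where
\[
\rho^2=|y-x'|^2+2t\,\nu(y)\cdot(y-x')+t^2\,.
\]
By convexity, the coefficients of this polynomial in $t$ are nonnegative. If $t=|t|e^{i\vartheta}$ with $|\vartheta|<\pi/2$, then $\arg\rho^2$ lies between $0$ and $2\vartheta$, and
\[
\Re(e^{-i\vartheta}\rho^2)\ge(|y-x'|^2+|t|^2)\cos\vartheta\,.
\]
Hence $u$ extends holomorphically to $\Re t>0$. The extension is smooth in $y$ and still solves $(\Delta+\lambda^2)u=0$.

On $\Sigma$ we have $0\le\arg(\lambda\rho)\le\pi/2$ and $|\partial_t\rho|\le C$. The standard bounds on Hankel functions in this sector give
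\[
|G(\rho)|+|G'(\rho)|\le k^C|y-x'|^{1-n}\,.
\]
So $|u|\le k^C\|f\|_{H^{n+3}}$ on $\Sigma$. By dominated convergence, $u\to f$ and $\partial_tu\to Nf$ boundedly as $t\to0$ in $\Sigma$. Integrating by parts along the ray, we obtain
\[
\int_\Sigma u\,(-\Delta-\lambda^2)v\;J\,\dd t\,\dd y=\int_\Gamma\big(f\,\partial_tv-v\,Nf\big)\big|_{t=0}\,,
\]
and the estimate follows.
\end{proof}

\subsection{Reduction to a confined Stark operator}
We now set
\[
\lambda=\lambda(\zeta)=k+k^{1/3}\zeta\,,
\]
with $\zeta$ in a bounded set. The model operator is
\[
\mathscr M_0=-\partial_\tau^2+2\kappa_0\tau-2e^{2i\pi/3}\zeta\quad\text{on }L^2(\R_+)\,,
\]
with domain $\{w\in H^2\cap H^1_0:\ \tau w\in L^2\}$. The Stark operator $-\partial^2_\tau+2\kappa_0\tau$ has the eigenvalues $(2\kappa_0)^{2/3}z_j$. Thus $\mathscr M_0$ is invertible except at the points
\begin{equation}\label{eq.zeta}
\zeta_j=2^{-\frac13}\kappa_0^{\frac23}z_j\,e^{-2i\pi/3}\,,\qquad\text{and}\qquad\Im\zeta_1=-\sigma_{\min}(\Ob)\,.
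\end{equation}
For other values of $\zeta$, the decaying solution of $\mathscr M_0w_0=0$ with $w_0(0)=1$ is
\[
w_0(\tau)=\frac{\mathrm{Ai}\big((2\kappa_0)^{1/3}\tau-z_1\zeta/\zeta_1\big)}{\mathrm{Ai}(-z_1\zeta/\zeta_1)}\,.
\]
The function $m(\zeta)=w_0'(0)$ is meromorphic, with a simple pole at each $\zeta_j$.

\begin{proposition}\label{prop.Airy}
Assume that $\Gamma$ is analytic. Let $U\subset\mathbb C$ be a bounded open set whose closure contains no $\zeta_j$. Let $I\subset U\cap\{\Im\zeta>0\}$ be a closed disc, and let $\alpha>0$. There is $c>0$ with the following property. For all large $k$ there exist $g\in C^\infty(\Gamma)$, with $\|g\|_{L^2}=1$ and $\|g\|_{H^2}\le k^C$, and a holomorphic function $\widetilde m$ on $U$, such that
\[
|\widetilde m-m|\le\alpha\ \text{ on }U\,,\qquad
\Big|e^{i\pi/3}k^{-\frac23}\int_\Gamma\bar g\,N(\lambda(\zeta))g-\widetilde m(\zeta)\Big|\le e^{-ck^{1/3}}\ \text{ on }I\,.
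\]
\end{proposition}

\begin{proof}
Let $\eps=k^{-1/3}$, and use analytic coordinates $y\in\R^{n-1}$ on $\Gamma$ centered at $A_0$. Take a geodesic through $A_0$ in a principal direction of curvature $\kappa_0$. Let $\phi$ be the distance in $\Gamma$ from another point of this geodesic, close to $A_0$. Near $A_0$, the function $\phi$ is analytic and $|\nabla_\Gamma\phi|=1$. Therefore
\[
\nabla_\Gamma\phi\cdot(1+tQ)^{-2}\nabla_\Gamma\phi=1-t\,q(y,t)\,,\qquad q(0,0)=2\kappa_0\,,
\]
with $q$ analytic. Put
\[
\Psi(y)=ik\phi(y)-\frac{y\cdot y}{\eps}\,,\qquad t=e^{i\pi/3}\eps^2\tau\,,\qquad
\mathscr M=e^{2i\pi/3}\eps^4\,e^{-\Psi}(-\Delta-\lambda^2)e^{\Psi}\,.
\]
For small complex $y$ and $t$ we have $\eps^3\nabla_\Gamma\Psi=O(1)$, $\eps^4\Delta_t\Psi=O(\eps)$, and
\begin{gather*}
\eps^4\,\nabla_\Gamma\Psi\cdot(1+tQ)^{-2}\nabla_\Gamma\Psi=-\eps^{-2}(1-tq)+O(|y|)\,,\\
\eps^4\lambda^2=\eps^{-2}+2\zeta+\eps^2\zeta^2\,.
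\end{gather*}
It follows that $\mathscr M=\mathscr M_0+\mathscr R$, where
\[
\mathscr R=r_0\,\tau+r_1\,\partial_\tau+r_2+\sum_{1\le|\mu|\le2}\tilde r_\mu\,(\eps\partial_y)^\mu\,,\qquad r_0=q-2\kappa_0\,.
\]
Let $\delta>0$ be small and $\eps\le\delta$. For $y$ in the complex polydisc of radius $\delta$, $|t|\le\delta$ and $\zeta\in U$, the coefficients are holomorphic in $(y,\zeta)$ and
\[
|r_0|+|r_1|+|r_2|\le C\delta\,,\qquad|\tilde r_\mu|\le C\,.
\]
Until $\delta$ is fixed, the constants do not depend on it. We extend the coefficients to all $\tau>0$ by making them constant in $\tau$ for $\eps^2\tau\ge\delta$.

We use the Agmon weight $e^{\delta\tau}$ and the norms
\[
\|w\|_Y=\|e^{\delta\tau}w\|_{L^2(\R_+)}\,,\qquad\|w\|_X=\|w''\|_Y+\|w'\|_Y+\|(1+\tau)w\|_Y\,.
\]
Since $e^{\delta\tau}\mathscr M_0e^{-\delta\tau}=\mathscr M_0+2\delta\partial_\tau-\delta^2$, a Neumann series gives $\|\mathscr M_0^{-1}\|_{Y\to X}\le C$ for small $\delta$, uniformly on $U$. Also $\|w_0\|_X\le C$. Define
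\[
w_{j+1}=-\mathscr M_0^{-1}\mathscr Rw_j\,,\qquad w=\sum_{0\le j<j_*}w_j\,,\qquad j_*=\lfloor\delta^2/(2\eps)\rfloor\,.
\]
Let $\|\cdot\|_{X,j}$ and $\|\cdot\|_{Y,j}$ be the suprema of these norms over the polydisc of radius $\delta-j\eps/\delta$. When we pass from one polydisc to the next, Cauchy's inequality bounds $(\eps\partial_y)^\mu$ by $2\delta^{|\mu|}$. Hence
\[
\|\mathscr Rw_j\|_{Y,j+1}+\|w_{j+1}\|_{X,j+1}\le C\delta\,\|w_j\|_{X,j}\,.
\]
Take $\delta$ so small that $C\delta\le1/2$. On the polydisc of radius $\delta/2$ we get
\begin{equation}\label{eq.w}
w|_{\tau=0}=1\,,\qquad\|w-w_0\|_X\le C\delta\,,\qquad\|\mathscr Mw\|_Y=\|\mathscr Rw_{j_*-1}\|_Y\le C2^{-j_*}\,.
\end{equation}
We fix $\delta$ so that, in addition, $|\partial_\tau w(y,0)-m(\zeta)|\le\alpha$.

Let $\chi_1(y)$ be a cut-off equal to $1$ for $|y|\le\delta/4$ and supported in $|y|<\delta/3$. Let $\chi_2(|t|)$ be equal to $1$ for $|t|\le\delta/2$ and supported in $|t|<\delta$. Set
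\[
g=\frac{\chi_1e^\Psi}{\|\chi_1e^\Psi\|_{L^2(\Gamma)}}\,,\qquad v=g\,\chi_2\,w\,,\qquad\widetilde m(\zeta)=\int_\Gamma|g|^2\,\partial_\tau w(y,0)\,.
\]
The denominator is of order $\eps^{(n-1)/4}$, so $\|g\|_{H^j}\le k^{C_j}$. The function $\widetilde m$ is holomorphic and $|\widetilde m-m|\le\alpha$.

On the support of $\nabla\chi_1$ we have $|e^\Psi|\le e^{-\delta^2/(16\eps)}$. On the support of $\chi_2'$ we have $e^{-\delta\tau}\le e^{-\delta^2/(2\eps^2)}$. Together with \eqref{eq.w}, this gives $\|(\Delta+\lambda^2)v\|_{L^2(\Sigma)}\le e^{-c/\eps}$. At $t=0$ we have $v=g$ and $\partial_tv=e^{-i\pi/3}k^{2/3}g\,\partial_\tau w$. Proposition~\ref{prop.green} with $f=\bar g$ and the symmetry of $N$ finish the proof.
\end{proof}

\section{Scattering determinant and deformed obstacles}\label{sec3}

\subsection{The scattering matrix}
For $\omega\in\Sp$ let $e_\omega(x)=e^{i\lambda\omega\cdot x}$. The total field is $u_\omega=e_\omega-P(e_\omega|_\Gamma)$, and we put $b_\omega=\partial_\nu u_\omega|_\Gamma$. If $w$ solves the Helmholtz equation near $\{|x|\ge r\}$, define
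\begin{equation}\label{eq.far}
w^\infty(\omega')=\int_{|x|=r}\big(w\,\partial_{|x|}e_{-\omega'}-e_{-\omega'}\,\partial_{|x|}w\big)\,.
\end{equation}
When the equation holds in all of $\Omega$, the sphere can be replaced by $\Gamma$. For $\psi\in L^2(\Sp)$ and $f\in L^2(\Gamma)$, set
\begin{align*}
E\psi&=\int_\Sp e_\omega|_\Gamma\,\psi(\omega)\,\dd\omega\,,& E^\sharp f(\omega')&=\int_\Gamma e_{-\omega'}f\,,\\
B\psi&=\int_\Sp b_\omega\,\psi(\omega)\,\dd\omega\,,& B^\sharp f(\omega')&=\int_\Gamma b_{-\omega'}f\,.
\end{align*}
The symmetry of $N$ gives $(Pf)^\infty=B^\sharp f$.

Let $\beta=\frac i2\lambda^{n-2}(2\pi)^{1-n}$. The scattering matrix $S(\lambda)$ is the identity on $L^2(\Sp)$ plus the operator with kernel $\beta\,u_\omega^\infty(\omega')$. We can compute $u_\omega^\infty$ either on $\Gamma$ or from $e_\omega^\infty=0$, and we find
\begin{equation}\label{eq.S}
S=1-\beta E^\sharp B=1-\beta B^\sharp E\,.
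\end{equation}
The operator $S-1$ is of trace class and is holomorphic away from the resonances. It is classical that $S(\lambda)$ is unitary for $\lambda>0$; see \cite{Me} and \cite[Section 4.4]{DZ}. By continuation, $\det S(\lambda)\,\overline{\det S(\bar\lambda)}=1$. Consequently,
\begin{equation}\label{eq.zero}
\text{if $\Im\lambda\ge0$ and $\det S(\lambda)=0$, then $\Im\lambda>0$ and $\bar\lambda$ is a resonance.}
\end{equation}

Where $\det S\neq0$, we define
\[
T(\lambda)=\beta\,BS^{-1}B^\sharp\,.
\]
This operator has a smooth kernel $T(x,y)$ on $\Gamma\times\Gamma$.

\begin{proposition}\label{prop.T}
We have
\begin{equation}\label{eq.Sinv}
S^{-1}=2-S+\beta E^\sharp TE\,.
\end{equation}
For real $\lambda$ we have $T=N-\overline N$, where $\overline Nf=\overline{N\bar f}$. In particular, $T(x,y)=T(y,x)$ for real $\lambda$.
\end{proposition}

\begin{proof}
By \eqref{eq.S}, $\beta E^\sharp TE=(1-S)S^{-1}(1-S)$, which is \eqref{eq.Sinv}.

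Let $\lambda$ be real. Then $G(|x|)-\overline{G(|x|)}=\beta\int_\Sp e_\omega(x)\,\dd\omega$. Insert this in Green's representation of an outgoing solution $w$ in $\Omega$. It shows that $w-\beta\int_\Sp e_\omega w^\infty(\omega)\,\dd\omega$ is incoming, that is, its complex conjugate is outgoing.

Given a smooth $f$, take $\psi=\beta S^{-1}B^\sharp f$ and $w=P(f+E\psi)$. Then
\[
\beta w^\infty=\beta B^\sharp f+(1-S)\psi=\psi\,.
\]
So $Pf-\int_\Sp u_\omega\psi(\omega)\,\dd\omega$ is the incoming solution with boundary value $f$. Its normal derivative is $\overline Nf$, and it also equals $Nf-B\psi=Nf-Tf$.
\end{proof}

\subsection{Deformations}
For a real $V\in C^\infty(\Sp)$, small in $C^3$, let $\Ob_V$ be the obstacle with support function $p+V$, and let $S_V$ be its scattering matrix. We identify $\Gamma$ with $\Sp$ through the Gauss map. The boundary of $\Ob_{\xi V}$ is then
\[
\{x+\xi\,\mathbf X(x):\ x\in\Gamma\}\,,\qquad\mathbf X=V\nu+\nabla_\Sp V\,.
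\]

\begin{proposition}\label{prop.unif}
Let $k$ be large and $\|V\|_{C^3}\le k^{-2}$. Then $S_{\xi V}(\lambda)-1$ extends to a holomorphic function on $\{|\xi|<3\}\times Z_k$ with values in the trace class, and
\begin{equation}\label{eq.det}
|\det S_{\xi V}(\lambda)|\le\exp(k^{n+2})\,.
\end{equation}
If moreover $|\Im\lambda|<c_0$, then
\begin{equation}\label{eq.trace}
\|S_{\xi V}-1\|_{\rm tr}\le k^C\,,\qquad\|S_{\xi V}-S\|_{\rm tr}\le k^C\|V\|_{C^3}\,.
\end{equation}
Finally, $\det S_V\to\det S$ as $\|V\|_{C^3}\to0$, locally uniformly in $\{\Re\lambda>0,\ \Im\lambda>0\}$.
\end{proposition}

\begin{proof}
Extend $\mathbf X$ to a vector field supported in a fixed thin collar of $\Gamma$, with $\|\mathbf X\|_{C^2}\le C\|V\|_{C^3}$. The pull-back of $-\Delta$ by $x\mapsto x+\xi\mathbf X(x)$ is $-\Delta+L_\xi$. Here $L_\xi$ has order two, and its coefficients are supported in the collar, holomorphic in $\xi$ and of size $O(|\xi|\,\|V\|_{C^3})$. By \eqref{eq.nt}, $\|L_\xi R\|\le1/2$ on $L^2(\Omega_r)$. The pulled-back total field of $\Ob_{\xi V}$ is therefore
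\begin{equation}\label{eq.pull}
\hat u_{\omega,\xi}=u_\omega-R(1+L_\xi R)^{-1}L_\xi u_\omega\,,
\end{equation}
and $S_{\xi V}-1$ has the kernel $\beta\,\hat u_{\omega,\xi}^\infty(\omega')$. These formulas are holomorphic in $(\xi,\lambda)$, and
\[
\|u_\omega\|_{H^2(\Omega_r)}\le k^Ce^{C|\Im\lambda|}\,,\qquad
\|\hat u_{\omega,\xi}-u_\omega\|_{H^2(\Omega_r)}\le k^Ce^{C|\Im\lambda|}\|V\|_{C^3}\,.
\]
On a compact manifold of dimension $n-1$, the trace norm of an operator is controlled by $2n$ derivatives of its kernel in the first variable. In \eqref{eq.far} these derivatives fall on $e_{-\omega'}$. This proves the holomorphy and \eqref{eq.trace}. The same argument for $\lambda$ in a fixed compact set proves the last assertion.

For \eqref{eq.det}, split $e_{-\omega'}$ in \eqref{eq.far} into its Taylor polynomial in $\omega'\in\mathbb C^n$ of degree $\lceil C_0k\rceil$ and a remainder. If $C_0$ is large, the remainder and its gradient in $x$ are $O(e^{-k})$ for $|\omega'|\le2$. Since $|\Im\lambda|<k^{1/2}$, we get $S_{\xi V}-1=K_1+K_2$ with
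\[
\operatorname{rank}K_1\le Ck^n\,,\qquad\|K_1\|\le e^k\,,\qquad\|K_2\|_{\rm tr}\le1\,.
\]
Weyl's inequality for singular values gives $|\det S_{\xi V}|\le e\,(2+e^k)^{Ck^n}$, and \eqref{eq.det} follows.
\end{proof}

The next computation uses the first and second domain derivatives, as in \cite{Ki,HR}.

\begin{proposition}\label{prop.second}
Let $\lambda\in Z_k$ with $\Im\lambda\ge0$ and $\det S(\lambda)\ne0$. Then
\[
\partial_\xi^2\log\det S_{\xi V}\big|_{\xi=0}=\tr(W_VT)-\tr(VTVT)\,,
\]
where $W_V=2VNV+(\tr Q)V^2+Q(\nabla_\Sp V,\nabla_\Sp V)$.
\end{proposition}

\begin{proof}
The signed distance from $x+\xi\mathbf X$ to $\Gamma$ is $\xi V+\frac{\xi^2}2Q(\nabla_\Sp V,\nabla_\Sp V)+O(\xi^3)$. The projection of this point on $\Gamma$ is $x+\xi\nabla_\Sp V+O(\xi^2)$. Since $\nabla_\Gamma V=Q\nabla_\Sp V$, the deformed boundary is the normal graph over $\Gamma$ of
\[
\xi V-\tfrac{\xi^2}2\,Q(\nabla_\Sp V,\nabla_\Sp V)+O(\xi^3)\,.
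\]
For each $j$, the function \eqref{eq.pull} is holomorphic near $\xi=0$ with values in $H^j(\Omega_r)$. So the total field of $\Ob_{\xi V}$ has $\xi$-derivatives $u'$ and $u''$ at $\xi=0$ that are outgoing solutions, smooth up to $\Gamma$. Differentiating the Dirichlet condition gives, on $\Gamma$,
\[
u'+Vb_\omega=0\,,\qquad u''+2V\partial_\nu u'+V^2\partial_t^2u_\omega-Q(\nabla_\Sp V,\nabla_\Sp V)\,b_\omega=0\,.
\]
The Helmholtz equation gives $\partial_t^2u_\omega=-(\tr Q)b_\omega$ on $\Gamma$. Thus $u'=-P(Vb_\omega)$ and $u''=P(W_Vb_\omega)$. The derivatives of $S_{\xi V}$ at $\xi=0$ are then
\[
S'=-\beta B^\sharp VB\,,\qquad S''=\beta B^\sharp W_VB\,.
\]
We conclude from $(\log\det S_{\xi V})''=\tr(S^{-1}S'')-\tr\big((S^{-1}S')^2\big)$ and the cyclicity of the trace.
\end{proof}

\section{Proof of the main theorem}\label{sec4}

Let $\mathcal P_\Lambda$ be the real span of the spherical harmonics of degree at most $\Lambda$. Put
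\[
\zeta_*=\Re\zeta_1\,,\qquad D_a=\{|\zeta-\zeta_*|<a\}\,,\qquad D_a^+=D_a\cap\{\Im\zeta\ge0\}\,.
\]
By \eqref{eq.zeta}, $\zeta_1\in D_a$ exactly when $a>\sigma_{\min}(\Ob)$. The theorem rests on the following statement.

\begin{proposition}\label{prop.main}
Assume that $\Gamma$ is analytic. Let $b>\sigma_{\min}(\Ob)$ and $0<\eta<1$. There is $c_*>0$ such that, for all large $k$, one can find $V\in\mathcal P_{k^{1+\eta}}$ and $\zeta\in D_b^+$ with
\[
\|V\|_{L^2(\Sp)}\le e^{-c_*k^{1/3}}\qquad\text{and}\qquad\det S_V(k+k^{1/3}\zeta)=0\,.
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm.main}]
For $j\ge1$, let $\mathcal U_j$ be the set of $\Ob\in\mathcal K^s$ for which $\det S$ has a zero $\lambda$ with
\[
\Re\lambda>j\,,\qquad0<\Im\lambda<\big(\sigma_{\min}(\Ob)+\tfrac1j\big)(\Re\lambda)^{1/3}\,.
\]
This set is open, by the last assertion of Proposition~\ref{prop.unif}, Hurwitz's theorem and the continuity of $\sigma_{\min}$.

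The obstacles whose support function is a finite sum of spherical harmonics are analytic and dense in $\mathcal K^s$. Let $\Ob$ be one of them. Since $s>3$, we can choose $\eta\in(0,1)$ with $(1+\eta)/s<1/3$. Apply Proposition~\ref{prop.main} with $b=\sigma_{\min}(\Ob)+1/(2j)$. If $s<\infty$, each of the norms of $V$ in $\mathcal G^s$ is at most
\[
\exp\big(Ck^{(1+\eta)/s}-c_*k^{1/3}\big)\,.
\]
If $s=\infty$, each $C^l$ norm is at most $k^{C_l}e^{-c_*k^{1/3}}$. In both cases $\Ob_V\to\Ob$ in $\mathcal K^s$ as $k\to\infty$, and $\Ob_V\in\mathcal U_j$ for large $k$. Hence $\mathcal U_j$ is dense.

By Baire's theorem, $\bigcap_j\mathcal U_j$ is a dense $G_\delta$ set. On this set $\sigma\le\sigma_{\min}$, by \eqref{eq.zero}. The opposite inequality is \eqref{eq.HL}.
\end{proof}

It remains to prove Proposition~\ref{prop.main}. Fix $a\in(\sigma_{\min}(\Ob),b)$. Let $\Lambda=k^{1+\eta}$ and $\varrho=e^{-c_*k^{1/3}}$, where $c_*>0$ will be chosen at the end. Suppose that, for some large $k$,
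\begin{equation}\label{eq.H}
\det S_V(\lambda(\zeta))\ne0\quad\text{for all $\zeta\in D_b^+$ and all $V\in\mathcal P_\Lambda$ with $\|V\|_{L^2}\le\varrho$}\,.
\end{equation}
Then $T$ is holomorphic near $D_b^+$. Its kernel is symmetric there, by Proposition~\ref{prop.T} and analytic continuation. We estimate $\|T\|_\infty=\sup_{\Gamma\times\Gamma}|T(x,y)|$ from both sides. Note that $\|V\|_{C^3}\le k^C\|V\|_{L^2}$ on $\mathcal P_\Lambda$, so Proposition~\ref{prop.unif} applies to every $V$ in \eqref{eq.H}.

\subsection{Upper bound}
We show that \eqref{eq.H} implies
\begin{equation}\label{eq.upper}
\sup_{\zeta\in D_a^+}\|T\|_\infty\le k^C\varrho^{-1}\,.
\end{equation}
Fix $a<a_1<a_2<b$.

\smallskip
\emph{Step 1: the logarithm of the determinant.}
Let $V$ be as in \eqref{eq.H}. For $\xi\in[-1,1]$ put $d_\xi(\zeta)=\det S_{\xi V}(\lambda(\zeta))$. This function has no zero in $D_b^+$ and has modulus one on the real axis. By reflection, $h=\log|d_\xi|$ extends to a harmonic function on $D_b$ that is odd in $\Im\zeta$:
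\[
h(\zeta_*+\rho e^{i\vartheta})=\sum_{l\ge1}h_l\,\rho^l\sin l\vartheta\,.
\]
By \eqref{eq.det}, $h\le k^{n+2}$ on $D_b^+$. Unitarity, \eqref{eq.trace} and Cauchy's inequality give
\[
|h_1|=|d_\xi'(\zeta_*)|\le k^{1/3}\|\partial_\lambda S_{\xi V}(\lambda(\zeta_*))\|_{\rm tr}\le k^C\,.
\]
On the half-circle of radius $a_2$ we therefore have
\[
\int_0^\pi|h|\sin\vartheta\,\dd\vartheta=2\int_0^\pi\max(h,0)\sin\vartheta\,\dd\vartheta-\frac\pi2a_2h_1\le k^C\,.
\]
Since $|\sin l\vartheta|\le l\sin\vartheta$, it follows that $|h_l|\le k^C\,l\,a_2^{-l}$. Hence
\begin{equation}\label{eq.log}
|\log d_\xi(\zeta)-\log d_\xi(\zeta_*)|=\Big|\sum_{l\ge1}h_l(\zeta-\zeta_*)^l\Big|\le k^C\quad\text{on }\overline{D_{a_1}^+}\,.
\end{equation}

\smallskip
\emph{Step 2: the second variation.}
Hypothesis \eqref{eq.H} concerns real $\xi$ only, so Cauchy's inequality in $\xi$ is not available on $D_a^+$. We use instead the argument behind Bernstein's theorem on separately analytic functions.

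For real $\zeta\in D_b$ and $|\xi|<3$, unitarity and \eqref{eq.trace} give $\|S^{-1}S_{\xi V}-1\|_{\rm tr}\le1/2$. So
\[
\ell(\xi,\zeta)=\tr\log(S^{-1}S_{\xi V})
\]
is holomorphic in $|\xi|<3$ and bounded by $1$. For $\xi\in[-1,1]$, it continues in $\zeta$ to $D_b^+$ as a branch of $\log(d_\xi/d_0)$, jointly continuous in $(\xi,\zeta)$. By \eqref{eq.log}, $|\ell|\le k^C$ on $[-1,1]\times\overline{D_{a_1}^+}$.

Consider the Chebyshev coefficients
\[
\ell_l(\zeta)=\frac2\pi\int_0^\pi\ell(\cos\vartheta,\zeta)\cos l\vartheta\,\dd\vartheta\,.
\]
They are continuous and bounded by $k^C$ on $\overline{D_{a_1}^+}$, and holomorphic in its interior. For real $\zeta$, shifting the contour to $\Im\vartheta=\log2$ gives $|\ell_l(\zeta)|\le2^{1-l}$. The two-constants theorem in the half-disc yields $\theta>0$, depending only on $a$ and $a_1$, such that
\[
|\ell_l|\le k^C2^{-\theta l}\quad\text{on }D_a^+\,.
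\]
The Chebyshev series can thus be differentiated term by term. The second derivative at $0$ of the $l$-th Chebyshev polynomial has modulus at most $l^2$. So $|\partial_\xi^2\ell(0,\zeta)|\le k^C$ on $D_a^+$. By Proposition~\ref{prop.second} and homogeneity in $V$,
\begin{equation}\label{eq.quad}
|\tr(W_VT)-\tr(VTVT)|\le k^C\varrho^{-2}\|V\|_{L^2}^2\,,\qquad V\in\mathcal P_\Lambda\,,\ \zeta\in D_a^+\,.
\end{equation}

\smallskip
\emph{Step 3: derivatives of the kernel.}
Fix $\zeta\in D_a^+$ and let $M=1+\|T\|_\infty$. We claim that
\begin{equation}\label{eq.Bern}
\|T\|_{C^j(\Gamma\times\Gamma)}\le C_jk^jM\,,\qquad j\ge0\,.
\end{equation}
The function $e^{\lambda x_0}u_\omega(x)$ is harmonic in $(-1,1)\times\Omega_r$. It vanishes on the analytic hypersurface $(-1,1)\times\Gamma$, and its $L^2$ norm is at most $e^{Ck}$. We use analytic regularity up to the boundary \cite{MN}: such a harmonic function extends holomorphically to a complex neighborhood of $\{0\}\times\Gamma$ that depends only on the geometry, and it is bounded there by a constant times its $L^2$ norm. Hence $b_\omega$ extends to a fixed complex neighborhood of $\Gamma$, with the bound $e^{Ck}$.

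By \eqref{eq.Sinv}, $\|S^{-1}\|\le e^kM$. The definition of $T$ now shows that $T(x,y)/M$ extends holomorphically to a fixed complex neighborhood of $\Gamma\times\Gamma$, with the bound $e^{Ck}$. At real points it is bounded by $1$.

In analytic local coordinates, restrict $T/M$ to a complex line through a real point, in a real direction. Apply the two-constants theorem in a half-disc of fixed radius. At height at most $1/k$ above the center, the arc has harmonic measure $O(1/k)$. So $|T|\le CM$ within distance $1/k$ of the real domain, and Cauchy's inequalities give \eqref{eq.Bern}.

\smallskip
\emph{Step 4: the square of the kernel.}
For $V\in\mathcal P_\Lambda$, estimates \eqref{eq.PN} and \eqref{eq.Bern} give
\[
|\tr(W_VT)|\le C\|W_V\|_{H^2\to L^2}\|T\|_{C^{2n+2}}\le k^CM\|V\|^2_{L^2}\,.
\]
We insert this in \eqref{eq.quad} and polarize. Since the kernel is symmetric, all $V_1,V_2\in\mathcal P_\Lambda$ of unit norm satisfy
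\begin{equation}\label{eq.coef}
\Big|\iint_{\Gamma\times\Gamma}V_1(x)\,T(x,y)^2\,V_2(y)\,\dd x\,\dd y\Big|=|\tr(V_1TV_2T)|\le k^C(\varrho^{-2}+M)\,.
\end{equation}
Let $\Theta(x,y)=T(x,y)^2/(\det Q(x)\det Q(y))$, seen as a function on $\Sp\times\Sp$. Let $\Theta_\Lambda$ be its orthogonal projection on the complex span of $\mathcal P_\Lambda\otimes\mathcal P_\Lambda$. The coefficients of $\Theta_\Lambda$ are bounded by \eqref{eq.coef}. There are at most $k^C$ of them, and the basis functions are bounded by $k^C$. Thus
\[
\|\Theta_\Lambda\|_\infty\le k^C(\varrho^{-2}+M)\,.
\]
By Sobolev's inequality and \eqref{eq.Bern},
\[
\|\Theta-\Theta_\Lambda\|_\infty\le C_j\Lambda^{n-j}\|\Theta\|_{H^j}\le C_jk^{(1+\eta)n-\eta j}M^2\le k^{-1}M^2\,,
\]
once $j$ is fixed large enough. Therefore
\[
(M-1)^2\le C\|\Theta\|_\infty\le k^C(\varrho^{-2}+M)+Ck^{-1}M^2\,.
\]
For large $k$ this gives $M\le k^C\varrho^{-1}$, which is \eqref{eq.upper}.

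\subsection{Lower bound}
We show that there is $c_1>0$, depending only on $\Ob$ and $a$, such that
\begin{equation}\label{eq.lower}
\sup_{\zeta\in D_a^+}\|T\|_\infty\ge e^{c_1k^{1/3}}\,.
\end{equation}
Only the case $V=0$ of \eqref{eq.H} is used here.

Let $\mathcal C$ be a circle around $\zeta_1$ whose closed disc lies in $D_a$ and contains no other $\zeta_j$. Let $I\subset D_a\cap\{\Im\zeta>0\}$ be a closed disc. Choose a connected open set $U\supset\mathcal C\cup I$ with closure in $D_a\setminus\{\zeta_j:\ j\ge1\}$. Since $m$ has a simple pole at $\zeta_1$, the number
\[
\alpha=\frac1{2\operatorname{length}(\mathcal C)}\Big|\oint_{\mathcal C}m\,\dd\zeta\Big|
\]
is positive. Let $c$, $g$ and $\widetilde m$ be given by Proposition~\ref{prop.Airy} for these data.

On $D_a^+$, define $F(\zeta)=\int_\Gamma\bar g\,Ng$ and $F_1(\zeta)=\int_\Gamma\bar g\,Tg$. By Proposition~\ref{prop.T} and the symmetry of $N$, we have $\overline F=F-F_1$ on the real axis. So the formula
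\[
F(\zeta)=\overline{F(\bar\zeta)-F_1(\bar\zeta)}\,,\qquad\Im\zeta\le0\,,
\]
extends $F$ holomorphically to $D_a$. By \eqref{eq.PN},
\begin{equation}\label{eq.F}
\sup_{D_a}|F|\le k^C+C\sup_{D_a^+}\|T\|_\infty\,.
\end{equation}

Put $\Phi=e^{i\pi/3}k^{-2/3}F-\widetilde m$ on $U$. Cauchy's theorem gives $\oint_{\mathcal C}F\,\dd\zeta=0$. Since $|\widetilde m-m|\le\alpha$,
\[
\Big|\oint_{\mathcal C}\Phi\,\dd\zeta\Big|=\Big|\oint_{\mathcal C}\widetilde m\,\dd\zeta\Big|\ge\alpha\operatorname{length}(\mathcal C)\,.
\]
On the other hand, $|\Phi|\le e^{-ck^{1/3}}$ on $I$. The two-constants theorem provides $\theta\in(0,1)$, depending only on $U$, $I$ and $\mathcal C$, such that
\[
\alpha\le\sup_{\mathcal C}|\Phi|\le e^{-c\theta k^{1/3}}\Big(\sup_U|\Phi|\Big)^{1-\theta}\,.
\]
The function $\widetilde m$ is bounded on $U$ uniformly in $k$. Together with \eqref{eq.F}, this proves \eqref{eq.lower} for large $k$, with $c_1=c\theta$.

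Finally, choose $c_*=c_1/2$. Then \eqref{eq.upper} and \eqref{eq.lower} contradict each other for all large $k$. So \eqref{eq.H} fails for all large $k$, which proves Proposition~\ref{prop.main}.

\end{document}
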